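# Mixing Rates for Conditional Sampling of Graphs and Contingency Tables

Claude

*Autonomous unpublished manuscript*

## Abstract

Scott and Gandy (2018) gave Markov chains for sampling graphs with prescribed degrees or strengths and an arbitrary set of fixed edges. They established ergodicity and asked whether the chains mix rapidly. We show that their unweighted sampler has polynomial relaxation time for every degree sequence and every set of fixed edges. With $n$ vertices and maximum degree $d_{\max}$, the bound is $nd_{\max}$ iterations for directed graphs, which is optimal up to a factor of four, and $2n^2d_{\max}^3$ iterations for undirected graphs. For complete contingency tables, both their weighted sampler and the classical $2\times2$ heat-bath chain have relaxation time polynomial in the dimensions, uniformly in the margins. Two limitations are also proved. With structural zeros the weighted sampler can be exponentially slow, and one iteration of the unweighted sampler can be exponentially long.

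## 1 Introduction

Exact conditional tests for networks and two-way tables are usually carried out by simulation. Ergodicity makes the resulting p-values consistent, but their accuracy after a given number of iterations depends on the spectral gap of the chain. Scott and Gandy (2018) proposed an unweighted graph sampler (UGS) and a weighted graph sampler (WGS), and left their rates of convergence open. This paper supplies such rates.

Our first subject is unweighted graphs. Without fixed edges, the switch chain mixes rapidly for all bipartite degree sequences (Fu et al., 2026), and a recent preprint covers all undirected ones (OpenAI, 2026a). Nie et al. (2026) deduce rapid mixing of their Snake sampler for binary matrices, and leave its analysis open when the diagonal is structurally zero. With general fixed edges the switch chain can be reducible or exponentially slow (Dyer et al., 2017).

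Allowing arbitrary fixed edges makes the problem as general as sampling perfect matchings. Polynomial-time algorithms exist for bipartite graphs (Jerrum et al., 2004; Chen et al., 2026; Chen and Liu, 2026), and one was recently announced for all graphs (OpenAI, 2026b). These are different algorithms from UGS, which has no weights to learn and no tuning parameters. In non-bipartite graphs, the chain of Jerrum et al. can fail for every choice of hole weights (Štefankovič et al., 2018). Theorem 4.3 nevertheless bounds the relaxation time of UGS, counted in iterations, on every instance.

Our second subject is tables of non-negative integers. The standard chain resamples a random $2\times2$ subtable (Diaconis and Sturmfels, 1998). It was shown to mix rapidly for two rows by Dyer and Greenhill (2000), and for any fixed number of rows by Cryan et al. (2006). Polynomial-time algorithms for arbitrary dimensions have since been built from auxiliary chains on enlarged state spaces (OpenAI, 2026c; see also Chen and Liu, 2026). To our knowledge, the mixing of the $2\times2$ chain itself has remained open. Theorem 5.3 settles it for all dimensions and margins, and gives the same conclusion for WGS.

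All proofs are in the appendix.

## 2 Notation and Background

Unweighted graphs have no multiple edges, and undirected ones have no loops. We write $\oplus$ for symmetric difference and $1_v$ for the unit vector at a coordinate $v$. The row and column sums of an array $x$ are $x_{i\cdot}$ and $x_{\cdot j}$.

For a function $f$ and a symmetric Markov kernel $Q$ on a finite set $\Omega$, put
$$
S_\Omega(f):=\min_{a\in\mathbb R}\sum_{x\in\Omega}(f(x)-a)^2,\qquad
\mathcal E_Q(f):=\tfrac12\sum_{x,y}Q(x,y)(f(x)-f(y))^2=\sum_x f(x)\,(f-Qf)(x).
$$
The *relaxation time* $\tau$ is the least constant such that $S_\Omega(f)\le\tau\,\mathcal E_Q(f)$ for all $f$. It is the reciprocal of the spectral gap.

Two standard consequences explain its relevance (Levin and Peres, 2017, chap. 12). A stationary run of length $T$ has effective sample size at least $T/(2\tau)$ for every statistic. Also, from any initial state, the lazy chain is within $\varepsilon$ of uniform in total variation after $\lceil2\tau\log(|\Omega|/\varepsilon)\rceil$ steps.

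## 3 A Variance Bound for Arrays

We begin with an inequality used for both samplers. It controls the variance of a function on feasible arrays by the increments of any extension to nearly feasible ones.

Let $E$ be a set of cells of an array. Give each $e\in E$ an integer capacity $s_e\ge1$, and let $\mathcal B:=\prod_{e\in E}\{0,\dots,s_e\}$. For integer vectors $r$ and $c$, define
$$
\Omega:=\{x\in\mathcal B:\ x_{i\cdot}\le r_i\text{ and }x_{\cdot j}=c_j\text{ for all }i,j\},
$$
and assume this set is non-empty. Let $\Lambda$ consist of the pairs $(x,e)$ such that $x$ and $x+1_e$ lie in $\mathcal B$, the row sums of $x$ are at most $r$, and the column sums of $x+1_e$ equal $c$.

**Lemma 3.1.** *Choose numbers $A_e\ge1$, and let $\kappa:=\max_{x\in\Omega}\sum_e x_e(x_e-1)/(2A_e)$. Every $F:\mathcal B\to\mathbb R$ satisfies*
$$
S_\Omega(F)\le\exp(\kappa)\sum_{(x,e)\in\Lambda}A_e\,\big(F(x+1_e)-F(x)\big)^2 .
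$$

The proof uses the discrete Bochner method of Boudou et al. (2006). Birth rates come from one factor of the measure and death rates from the other, as in the main Poincaré inequality of Chen and Liu (2026) on the Boolean cube. Lemma 3.1 is an integer-valued, hard-constraint variant of their inequality, and we claim no novelty for the method.

## 4 Sampling Unweighted Graphs

Let $\mathcal G$ be the set of graphs, directed or undirected, that have a given degree sequence and a given status on each of an arbitrary set of possible edges. Assume $|\mathcal G|\ge2$. Call a possible edge *free* if it belongs to some, but not all, members of $\mathcal G$.

Let $H$ be the graph formed by the free edges, without isolated vertices. In the directed case we first split each vertex into a tail and a head, so that $H$ is undirected and bipartite. Then $\mathcal G$ is identified with the set of subgraphs of $H$ with a certain degree vector $d$, and
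$$
1\le d_v\le\deg_H(v)-1\quad\text{for every vertex }v\text{ of }H. \tag{1}
$$
The *anchors* are the heads in the directed case, and all vertices of $H$ otherwise. Let $n$ be their number, and let $d_{\max}$ be the largest $d_w$ over anchors $w$. These are at most the order and the maximum (in-)degree of the original graphs.

An iteration of UGS (Scott and Gandy, 2018, Algorithm 1) draws an anchor $w$ uniformly and sets $v=w$. It then repeats the following *swap* until $v=w$ again.

1. Delete a uniformly chosen current edge $uv$ at $v$, other than the edge just added.
2. Add a uniformly chosen absent edge $uv'$ of $H$ at $u$, other than the edge just deleted, and set $v=v'$.

Write $Q_w$ for the kernel given the anchor $w$. The kernel of UGS is $Q=n^{-1}\sum_wQ_w$.

### 4.1 Properties of UGS

We associate a network $\Gamma_w$ with each anchor. Its nodes are subgraphs of $H$. A *lower node at $u$* has degrees $d-1_w-1_u$, and an *upper node at $v$* has degrees $d-1_w+1_v$. Both $u=w$ and $v=w$ are allowed. A lower node $Z$ at $u$ has a *link* to the upper node $Z+uv$ for each edge $uv$ of $H$ absent from $Z$.

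The upper nodes at $w$ form $\mathcal G$, which we call the *boundary*. All other nodes are *interior*, and by (1) each has at least two links. An iteration anchored at $w$ is exactly a non-backtracking random walk on $\Gamma_w$, run from the boundary until it next reaches the boundary.

For a function $F$ on the nodes, let $\|\nabla F\|_w^2$ be the sum of its squared increments over the links of $\Gamma_w$.

**Lemma 4.1.** *Each $Q_w$ is symmetric. Every $f:\mathcal G\to\mathbb R$ has an extension $F_w$ to $\Gamma_w$ with $\|\nabla F_w\|_w^2\le d_w\,\mathcal E_{Q_w}(f)$.*

In other words, forbidding backtracking can only help. Neal (2004) proves a related statement for asymptotic variances. The next lemma shows that the networks, taken together, have no bottleneck.

**Lemma 4.2.** *For each anchor $w$, let $F_w$ be any extension of $f:\mathcal G\to\mathbb R$ to $\Gamma_w$.*

*(a) In the directed case, $S_{\mathcal G}(f)\le\sum_w\|\nabla F_w\|_w^2$.*

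*(b) In the undirected case, $S_{\mathcal G}(f)\le4M\sum_wd_w\|\nabla F_w\|_w^2$, where $M:=\frac12\sum_vd_v$.*

Part (a) follows from Lemma 3.1. Part (b) needs a different argument, based on the gadget of Tutte (1954) and the encoding by complementary matchings of Jerrum and Sinclair (1989). That encoding normally costs the ratio of near-perfect to perfect matchings, which may be exponential. We make the ratio cancel by anchoring at the most numerous defect pattern. We then condition on one edge at that anchor and choose the anchor afresh.

**Theorem 4.3.** *For every degree sequence and every set of fixed edges and non-edges, the relaxation time of UGS satisfies*
$$
\tau\le n\,d_{\max}\quad\text{(directed graphs)},\qquad\qquad \tau\le2n^2d_{\max}^3\quad\text{(undirected graphs)}.
$$
*For every even $n\ge2$ and every $d_{\max}\ge1$, some directed instance has $\tau\ge nd_{\max}/4$.*

### 4.2 The Cost of an Iteration

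Scott and Gandy show that an iteration has finite expected length. In stationarity this length can be computed exactly. Let $\nu(b)$ be the number of subgraphs of $H$ with degree vector $b$.

We will use the following bipartite graph $R_k$ twice. A *chain* has rows $a_i,a_i'$ and columns $b_i,b_i'$ for $1\le i\le k$. For each $i$, both of these rows are joined to both of these columns, forming a *block*. In addition, $b_i$ is joined to $a_{i+1}$ for $i<k$. To form $R_k$, take two chains, a column $b_0$ joined to both copies of $a_1$, and a row $a_*$ joined to both copies of $b_k$. Columns are heads, all prescribed degrees are one, and all other edges are forbidden.

**Proposition 4.4.** *From a uniform state, the expected number of swaps in an iteration anchored at $w$ is*
$$
1+\sum_{v\ne w}\frac{d_v+1}{d_w}\cdot\frac{\nu(d-1_w+1_v)}{\nu(d)} .
$$
*On $R_k$ with $w=b_0$, this is at least $2^k$.*

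The total work per effective sample is therefore polynomial whenever the displayed ratios of counts are polynomially bounded. Theorem 4.3 itself needs no such condition.

## 5 Sampling Weighted Graphs

Let $\mathcal X$ be the set of $I\times J$ non-negative integer tables with row sums $r$, column sums $c$ and total $N$. Assume $I,J\ge2$, and put $p:=\max(I,J)$. Such a table is a weighted graph with edges from rows to columns. The case $I=J$ includes weighted digraphs with loops allowed and no fixed edges.

For a $2\times2$ subarray $q$, let $B_q$ be the table equal to $\begin{pmatrix}1&-1\\-1&1\end{pmatrix}$ on $q$ and zero elsewhere. A *$q$-line* is a set $(x+\mathbb ZB_q)\cap\mathcal X$ with $x\in\mathcal X$. The Diaconis–Sturmfels chain (DS) draws $q$ uniformly and moves to a uniform point on the current $q$-line.

WGS instead selects its direction by a walk. It starts at a uniform non-zero column $W_0$. It then alternates between moving to a uniform row with a positive entry in the current column, and moving to a uniform column permitted in the current row. It never reverses its last step, and it closes the walk at $W_0$ as soon as this is allowed. If no step is available, the table is left unchanged.

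Let $z$ be the closed walk up to reversal, and let $\mathbb V_x(z)$ be the probability of selecting it from $x$. Alternating signs along $z$ define a direction. WGS moves to a table $y$ on the line through $x$ in that direction, with probability proportional to $\mathbb V_y(z)$.

### 5.1 Complete Tables

Let $s_q$ be the smallest of the two row sums and two column sums that meet $q$. Define
$$
U_q(f):=\sum_{x:\ x,\,x+B_q\in\mathcal X}\big(f(x+B_q)-f(x)\big)^2,\qquad
D_q(f):=\sum_{q\text{-lines }L}S_L(f),\qquad D(f):=\sum_qD_q(f).
$$
The first step is a bound in terms of unit moves, each weighted by its own scale.

**Lemma 5.1.** *Every $g:\mathcal X\to\mathbb R$ satisfies $S_{\mathcal X}(g)\le12p^3\sum_qs_q^2\,U_q(g)$.*

This already gives $\tau\le6p^7N^2$ for the $\pm1$ walk of Diaconis and Gangolli (1995).

To remove the dependence on the margins, we apply Lemma 5.1 to a smoothed function on the tables whose entries are not too small. We then move all other tables into that set. The use of an inner region goes back to Dyer et al. (1997). Defect repairs, and moves that borrow from large entries of a row and a column, also appear in OpenAI (2026c).

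**Lemma 5.2.** *Every $f:\mathcal X\to\mathbb R$ satisfies $S_{\mathcal X}(f)\le2400\,p^{17}D(f)$.*

**Theorem 5.3.** *For all $I$, $J$ and all margins,*
$$
\tau_{\rm DS}\le600\,p^{21},\qquad\tau_{\rm WGS}\le2400\,p^{21}.
$$

Since $|\mathcal X|\le(N+1)^{IJ}$, both mixing times are polynomial in $I$, $J$, $\log(N+1)$ and $\log(1/\varepsilon)$. Here each iteration alters at most four cells.

### 5.2 Incomplete Tables

Theorem 5.3 does not extend to arbitrary fixed cells. Regard $R_k$ as a $(4k+1)\times(4k+1)$ table with unit margins, whose non-edges are structural zeros.

**Proposition 5.4.** *On $R_k$, WGS has $\tau\ge2^{k-3}$.*

## 6 Discussion

The question of Scott and Gandy has different answers for their two samplers. UGS always has relaxation time polynomial in the number of vertices, although its iterations can be long. WGS mixes rapidly on every complete table, but not on every incomplete one.

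Some gaps remain. For undirected graphs of bounded degree we prove $\tau=O(n^2)$, while disjoint unions of four-cycles give only a lower bound of order $n$. We have not been able to decide whether Lemma 4.2(a) holds, up to a constant, in the undirected case.

The exponent in Theorem 5.3 is too large to guide practice, and we do not expect it to be sharp. A natural target for DS is $\binom I2\binom J2$. We have also not treated WGS on undirected weighted graphs, or on special patterns of structural zeros such as the diagonal.

## A Proofs

### Proof of Lemma 3.1

Fix $0<\varepsilon<1$, and let $a_i(t):=\varepsilon^{\max(t-r_i,0)}$ and $b_j(t):=\varepsilon^{|t-c_j|}$. On $\mathcal B$ define
$$
P(x):=\prod_e\prod_{l=0}^{x_e-1}\frac{A_e}{A_e+l},\qquad
\pi(x):=P(x)\prod_ia_i(x_{i\cdot})\prod_jb_j(x_{\cdot j}).
$$
Then $P\le1$ everywhere, and $P\ge\exp(-\kappa)$ on $\Omega$. Put
$$
\beta_j(t):=\frac{b_j(t+1)}{b_j(t)},\quad
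\delta_i(t):=\frac{a_i(t-1)}{a_i(t)},\quad
\gamma_e(k):=A_e\mathbf 1\{k<s_e\},\quad
\eta_e(k):=(A_e+k-1)\mathbf 1\{k>0\}.
$$
The functions $\beta_j$ and $\gamma_e$ are non-increasing. The function $\delta_i$ is non-decreasing and at least $1$. Also $\eta_e(k)-\eta_e(k-1)\ge1$ for $k\ge1$.

Consider the irreducible continuous-time chain on $\mathcal B$ in which cell $e=(i,j)$ rises by one at rate $\lambda_e(x):=\beta_j(x_{\cdot j})\gamma_e(x_e)$, and falls by one at rate $\mu_e(x):=\delta_i(x_{i\cdot})\eta_e(x_e)$. It is reversible, because for $y=x+1_e\in\mathcal B$,
$$
\pi(x)\lambda_e(x)=\pi(y)\mu_e(y)=A_eP(x)\prod_ia_i(x_{i\cdot})\prod_jb_j(y_{\cdot j}). \tag{2}
$$
Write $\nabla_e^\pm F(x):=F(x\pm1_e)-F(x)$. The generator is $\mathcal LF=\sum_e(\lambda_e\nabla^+_eF+\mu_e\nabla^-_eF)$. Here and below, terms with a zero rate are omitted.

For cells $e,e'$, possibly equal, let $R(x;e,e'):=\pi(x)\lambda_e(x)\lambda_{e'}(x+1_e)$. This is symmetric in $e$ and $e'$. With $y=x+1_e$ and $z=y+1_{e'}$, equation (2) gives
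$$
R(x;e,e')=\pi(y)\mu_e(y)\lambda_{e'}(y)=\pi(z)\mu_{e'}(z)\mu_e(z-1_{e'}).
$$
With $y'=x+1_{e'}$, the squared second difference splits into four corner terms:
$$
(\nabla_e^+\nabla_{e'}^+F)^2(x)=(\nabla^+_eF\,\nabla^+_{e'}F)(x)+(\nabla^-_eF\,\nabla^+_{e'}F)(y)+(\nabla^+_eF\,\nabla^-_{e'}F)(y')+(\nabla^-_eF\,\nabla^-_{e'}F)(z).
$$
Multiply by $R$ and sum over $x,e,e'$. The two middle terms reproduce exactly the mixed terms of $\sum_x\pi(\mathcal LF)^2$. Hence
$$
\sum_x\pi(\mathcal LF)^2=\sum_{x,e,e'}R\,(\nabla_e^+\nabla_{e'}^+F)^2+\sum_x\pi(x)\big(T^+(x)+T^-(x)\big),
$$
where
$$
T^+(x):=\sum_{e,e'}\lambda_e(x)\big[\lambda_{e'}(x)-\lambda_{e'}(x+1_e)\big]\nabla^+_eF\,\nabla^+_{e'}F,
$$
$$
T^-(x):=\sum_{e,e'}\mu_e(x)\big[\mu_{e'}(x)-\mu_{e'}(x-1_e)\big]\nabla^-_eF\,\nabla^-_{e'}F .
$$

Only pairs in a common column contribute to $T^+$. With $t=x_{\cdot j}$, column $j$ contributes
$$
\beta_j(t)\big[\beta_j(t)-\beta_j(t+1)\big]\Big(\sum_e\gamma_e\nabla_e^+F\Big)^2+\beta_j(t+1)\sum_e\lambda_e\big[\gamma_e(x_e)-\gamma_e(x_e+1)\big](\nabla_e^+F)^2\ge0,
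$$
where the sums run over that column. Similarly, with $t=x_{i\cdot}$, row $i$ contributes to $T^-$ the amount
$$
\delta_i(t)\big[\delta_i(t)-\delta_i(t-1)\big]\Big(\sum_e\eta_e\nabla_e^-F\Big)^2+\delta_i(t-1)\sum_e\mu_e\big[\eta_e(x_e)-\eta_e(x_e-1)\big](\nabla_e^-F)^2\ge\sum_e\mu_e(\nabla_e^-F)^2 .
$$
Therefore
$$
\sum_x\pi(\mathcal LF)^2\ge\sum_{x,e}\pi\mu_e(\nabla^-_eF)^2=-\sum_x\pi F\,\mathcal LF\quad\text{for all }F.
$$
Every non-zero eigenvalue of $-\mathcal L$ is thus at least $1$, and so
$$
\exp(-\kappa)\,S_\Omega(F)\le\min_a\sum_{x\in\mathcal B}\pi(x)(F(x)-a)^2\le\sum_{x,e}\pi(x)\lambda_e(x)\big(\nabla_e^+F(x)\big)^2 .
$$
By (2), $\pi(x)\lambda_e(x)$ is at most $A_e$ on $\Lambda$, and tends to zero off $\Lambda$ as $\varepsilon\to0$. ∎

### Proof of Lemma 4.1

Every node is joined to the boundary. To see this, fix $G\in\mathcal G$. A lower node $Z$ at $u$ lacks an edge of $G$ at $u$, and an interior upper node $Z$ at $v$ has an edge at $v$ outside $G$. In either case some link decreases $|Z\oplus G|$.

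View the walk as a chain on directed links, and write $\bar a$ for the reverse of $a$. Extend the chain by reflection, so that on reaching the boundary along $a$ it continues along $\bar a$. Its transition matrix is doubly stochastic, so every communicating class is closed.

Call a link *good* if both its directions lie in one class, and that class contains a link leaving the boundary. Links at the boundary are good. If $a$ and $b$ are distinct links leaving an interior node, then $\bar a\to b$ and $\bar b\to a$ are possible transitions, so $b$ is good whenever $a$ is. Hence all links are good. In particular, the walk reaches the boundary almost surely from every directed link.

An excursion from the boundary has probability $d_w^{-1}\prod(k-1)^{-1}$, where $k$ runs over the degrees of the interior nodes visited, with multiplicity. Its reverse has the same probability, so $Q_w$ is symmetric.

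Let $\phi(a)$ be the expected value of $f$ at the first boundary node reached by a walk that begins by traversing $a$. Define the current $C(a):=\phi(\bar a)-\phi(a)$. Set $F_w=f$ on the boundary. At an interior node $x$, let $F_w(x)$ be the mean of $\phi$ over the links leaving $x$.

If $a$ leaves an interior node $x$ of degree $k$, then $\phi(\bar a)=(kF_w(x)-\phi(a))/(k-1)$. It follows that
$$
F_w(x)-\phi(a)=\rho_x\,C(a),\qquad\rho_x:=1-1/k\in[\tfrac12,1],
$$
and that the currents leaving $x$ sum to zero. At a boundary node $x$ we have $\phi(\bar a)=f(x)$, so the displayed identity holds with $\rho_x:=1$. For a link $a$ from $x$ to $y$, this gives
$$
F_w(x)-F_w(y)=(\rho_x+\rho_y-1)\,C(a),\qquad 0\le\rho_x+\rho_y-1\le1 .
$$
Summing by parts, with each link oriented once,
$$
d_w\,\mathcal E_{Q_w}(f)=\sum_{x\in\mathcal G}f(x)\sum_{a\text{ leaving }x}C(a)=\sum_{a:\,x\to y}\big(F_w(x)-F_w(y)\big)C(a)\ge\|\nabla F_w\|_w^2 .\qquad∎
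$$

### Proof of Lemma 4.2

**Part (a).** Apply Lemma 3.1 with the heads as rows, the tails as columns, the edges of $H$ as cells, margins $d$, and $s_e=A_e=1$. Then $\kappa=0$. The two sets of margins have equal totals, so $\Omega=\mathcal G$.

If $(x,e)\in\Lambda$, then $x$ is one edge short at the tail of $e$ and at exactly one head $w$. Thus $x$ and $x+1_e$ form a link of $\Gamma_w$. An interior node has only one deficient head, so different networks meet only in $\mathcal G$. The functions $F_w$ therefore combine into a single function $F$, which we set to zero elsewhere. Lemma 3.1 now gives the claim.

**Part (b).** We prove the inequality by induction on $M$, for every simple graph $H$ and every $d$ with $\mathcal G\ne\emptyset$. Condition (1) is not needed. The case $M=0$ is trivial, so let $M\ge1$.

Choose vertices $w,v$, possibly equal, that maximise $\nu(d-1_w-1_v)$. The maximum $\nu^*$ is positive. Let $G$ be uniform on $\mathcal G$, and let $e^*$ be a uniform edge of $G$ at $w$. The main step is
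$$
|\mathcal G|\operatorname{Var}\big(\mathbb E[f(G)\mid e^*]\big)\le4M\,\|\nabla F_w\|_w^2 . \tag{3}
$$

*Deduction from (3).* Let $\mathcal G_e$ consist of the members of $\mathcal G$ that contain $e$. By the law of total variance,
$$
S_{\mathcal G}(f)=|\mathcal G|\operatorname{Var}\big(\mathbb E[f(G)\mid e^*]\big)+\frac1{d_w}\sum_{e\ni w:\ \mathcal G_e\neq\emptyset}S_{\mathcal G_e}(f).
$$
For $e=wx$, deleting $e$ identifies $\mathcal G_e$ with the instance $(H-e,\ d-1_w-1_x)$. The networks of that instance embed in the $\Gamma_u$, using only links whose lower node contains $e$. A lower node has at most $d_w$ edges at $w$, so each link arises for at most $d_w$ choices of $e$. By induction, the second term is at most
$$
4M\sum_u(d-1_w)_u\,\|\nabla F_u\|_u^2.
$$
Adding (3) completes the induction.

*The gadget.* To prove (3), build a graph with $d_u$ *stubs* for each vertex $u$ of $H$, and two *ports* $e_u,e_{u'}$ for each edge $e=uu'$. Join the two ports by a *bridge*, and join each port $e_u$ to every stub of $u$. For a matching $X$ of this graph, let $[X]$ be the set of edges of $H$ whose bridges are not in $X$. Each member of $\mathcal G$ equals $[X]$ for exactly $\ell:=\prod_ud_u!$ perfect matchings $X$.

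Fix distinct stubs $w^\circ$ of $w$ and $v^\circ$ of $v$. This is possible when $w=v$, since $\nu^*>0$. Let $\mathcal Y$ be the set of matchings that miss exactly these two stubs. Then
$$
|\mathcal Y|=\nu^*\prod_u(d-1_w-1_v)_u!\ \ge\ \frac{\nu^*\ell}{d_wd_v}.
$$
Let $X$ be a uniform perfect matching, and let $Y$ be an independent uniform member of $\mathcal Y$. We may take $G=[X]$, with $e^*$ the edge whose port is matched to $w^\circ$ in $X$.

The set $X\oplus Y$ contains a path
$$
\Pi:\quad w^\circ=y_0,\ x_1,\ y_1,\ \dots,\ x_k=v^\circ,\qquad y_{i-1}x_i\in X,\quad x_iy_i\in Y .
$$
The map $(X,Y)\mapsto(Y\oplus\Pi,\ X\oplus\Pi)$ is an involution of the sample space, so $X\oplus\Pi$ is independent of $Y\oplus\Pi$. The latter matches $w^\circ$ as $X$ does. Thus $X\oplus\Pi$ is independent of $e^*$, and
$$
\operatorname{Var}\big(\mathbb E[f(G)\mid e^*]\big)\le\mathbb E\big(f([X])-F_w([X\oplus\Pi])\big)^2 . \tag{4}
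$$

*A walk in $\Gamma_w$.* Let $X_i$ be $X$ switched along $\Pi$ from $y_0$ to $x_i$. It misses exactly $w^\circ$ and $x_i$. So $[X_i]$ is a lower node of $\Gamma_w$ if $x_i$ is a stub, and an upper node if $x_i$ is a port. Also $[X_1]=[X]$ and $X_k=X\oplus\Pi$.

The step from $X_i$ to $X_{i+1}$ changes the node only if $x_iy_i$ or $y_ix_{i+1}$ is a bridge, and it then crosses one link. The number of crossings is at most $|[X]\oplus[Y]|\le2M$.

*Counting crossings.* Fix a link between a lower node $Z$ at $u$ and $Z+e$, where $e=uu'$, and fix a direction. Suppose that step $i$ makes this crossing. Then $y_i=e_u$.

One of $X_i$ and $X_{i+1}$ projects to $Z$, and it misses $w^\circ$ and one further stub of $u$. There are $\ell/d_w$ such matchings, including when $u=w$. Given the link and the direction, each of them determines $X_i$.

Let $Y_i$ be $Y$ switched along $\Pi$ from $y_0$ to $y_i$. It misses exactly $e_u$ and $v^\circ$, so $[Y_i]-e$ has degrees $d-1_{u'}-1_v$. By the maximality of $\nu^*$, there are at most $\nu^*\ell/d_v$ possibilities for $Y_i$.

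Finally, $X_i\oplus Y_i=(X\oplus Y)-x_iy_i$, and its component containing $w^\circ$ is the path from $y_0$ to $x_i$. So $(X_i,Y_i)$ determines $(X,Y,i)$. The expected number of crossings of this link in this direction is therefore at most
$$
\frac{(\ell/d_w)(\nu^*\ell/d_v)}{\ell\,|\mathcal G|\,|\mathcal Y|}\le\frac1{|\mathcal G|}.
$$
By the Cauchy–Schwarz inequality, the right side of (4) is at most $2M\cdot2\|\nabla F_w\|_w^2/|\mathcal G|$. This proves (3). ∎

### Proof of Theorem 4.3

Use the extensions from Lemma 4.1 in Lemma 4.2, and note that $\sum_w\mathcal E_{Q_w}=n\,\mathcal E_Q$. This gives $\tau\le nd_{\max}$ in the directed case. In the undirected case it gives $\tau\le4Mnd_{\max}^2$, and $2M\le nd_{\max}$.

For the lower bound, take two heads of degree $d_{\max}$, and $2d_{\max}$ tails of degree one, each permitted to use either head. Add $n/2-1$ disjoint copies of the same construction with $d_{\max}$ replaced by $1$, and forbid all other edges.

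Let $f=\pm1$ record the head used by one fixed tail of the first component. By symmetry, $S_{\mathcal G}(f)=|\mathcal G|$. An iteration anchored in that component exchanges a uniform tail of one head with a uniform tail of the other. So $f$ changes with probability $2/(nd_{\max})$, and $\mathcal E_Q(f)=4|\mathcal G|/(nd_{\max})$. ∎

### Proof of Proposition 4.4

Let $|\Gamma_w|$ be the number of links. The reflected chain in the proof of Lemma 4.1 preserves the uniform law on the $2|\Gamma_w|$ directed links. Each of its classes meets the set of $d_w|\mathcal G|$ links leaving the boundary. By Kac's formula, the mean return time to this set from a uniform member is $2|\Gamma_w|/(d_w|\mathcal G|)$.

A swap traverses two links, so the mean number of swaps is $|\Gamma_w|/(d_w|\mathcal G|)$. Counting links at their upper nodes gives
$$
|\Gamma_w|=d_w\nu(d)+\sum_{v\ne w}(d_v+1)\,\nu(d-1_w+1_v),
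$$
and the formula follows.

In a perfect matching of $R_k$, the column $b_0$ is matched into one chain. This forces the matching along that chain, as far as $a_*$. The blocks of the other chain are matched internally, in two ways each. Hence $|\mathcal G|=2^{k+1}$.

Matching all $2k$ blocks internally gives $4^k$ lower nodes at $a_*$, each with two links. So $|\Gamma_{b_0}|/|\mathcal G|\ge2^k$. ∎

### Proof of Lemma 5.1

Delete rows and columns with zero sum. We may assume that at least two of each remain, and that $c_J$ is the largest column sum.

Apply Lemma 3.1 to the cells $e=(i,j)$ with $j<J$, taking $s_e:=\min(r_i,c_j)$ and $A_e:=ps_e^2$. Filling in the last column identifies $\Omega$ with $\mathcal X$. For $x\in\Omega$,
$$
\sum_e\frac{x_e^2}{2A_e}\le\frac1{2p}\sum_e\frac{x_e}{s_e}\le\frac1{2p}\sum_{i,j}x_{ij}\Big(\frac1{r_i}+\frac1{c_j}\Big)\le1 .
$$
Hence every extension $F$ of $g$ satisfies
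$$
S_{\mathcal X}(g)\le3p\sum_{(x,e)\in\Lambda}s_e^2\big(F(x+1_e)-F(x)\big)^2 . \tag{5}
$$

Two kinds of array outside $\Omega$ occur in (5). A *short* array obeys the row bounds, and has one column $j$ short by one. An *overfull* array has the correct column sums, and one row $i$ exceeds its bound by one.

In both cases the non-negative slacks $r_k-x_{k\cdot}$ sum to $c_J+1$. Let $k$ be the first row with the largest slack. This slack is positive, and $r_k\ge c_J/p$. In the overfull case, let $l$ be the first column holding a largest entry of row $i$. Then $c_l\ge x_{il}\ge r_i/p>0$. Define
$$
F(x):=g(x+1_{kj})\quad\text{if }x\text{ is short},\qquad F(x):=g(x-1_{il}+1_{kl})\quad\text{if }x\text{ is overfull}.
$$

Take $(x,e)\in\Lambda$ with $e=(i,j)$, so that $x$ is short in column $j$. If $x+1_e$ is overfull, it selects the same row $k$ as $x$, and it selects some column $l$. Otherwise $x+1_e\in\Omega$, and we put $l:=J$. In both cases $F(x)=g(T)$ and $F(x+1_e)=g(T')$, where $T$ is the full table represented by $x+1_{kj}$, and
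$$
T'=T+1_{ij}-1_{kj}-1_{il}+1_{kl}.
$$
Either $T'=T$, or $T'-T=\pm B_q$ for the subarray $q$ on rows $i,k$ and columns $j,l$. In the latter case, the bounds on $r_k$ and $c_l$, together with $c_J\ge c_j$, give $s_e\le ps_q$.

Given $q$ and the unordered pair $\{T,T'\}$, there are at most four choices for $e$. Each determines $x$, since $T$ is the table with the smaller entry at $e$ and $k$ is the other row of $q$. So the right side of (5) is at most $12p^3\sum_qs_q^2U_q(g)$. ∎

### Proof of Lemma 5.2

For every $q$ and every integer $t$,
$$
\sum_{x:\ x,\,x+tB_q\in\mathcal X}\big(f(x+tB_q)-f(x)\big)^2\le4D_q(f). \tag{6}
$$
Indeed, compare both values with the mean of $f$ on their common line, and note that each table occurs in at most two pairs.

Put $s_{ij}:=\min(r_i,c_j)$ and $\theta_{ij}:=\lfloor s_{ij}/(2p^5)\rfloor$. Let $\mathcal X^\circ:=\{x\in\mathcal X:x\ge\theta\}$. Subtracting $\theta$ identifies $\mathcal X^\circ$ with the set of all tables having certain non-negative margins, no larger than $r$ and $c$. So $\mathcal X^\circ$ is non-empty, and Lemma 5.1 holds on it with the original weights $s_q$.

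*Smoothing.* Let $h_q:=1+\lfloor s_q/(2p^7)\rfloor$, and let the $\xi_q$ be independent and uniform on $\{0,\dots,h_q-1\}$. A cell $(i,j)$ lies in fewer than $p^2$ subarrays, each with $s_q\le s_{ij}$. Hence $\sum_{q\ni(i,j)}(h_q-1)\le\theta_{ij}$. Adding any partial sum of $\sum_q\xi_qB_q$ to a member of $\mathcal X^\circ$ therefore gives a member of $\mathcal X$. Define
$$
g(x):=\mathbb E\,f\Big(x+\sum_q\xi_qB_q\Big),\qquad x\in\mathcal X^\circ .
$$

Suppose that $x$ and $x+B_q$ lie in $\mathcal X^\circ$, and put $\zeta:=\sum_{q'\ne q}\xi_{q'}B_{q'}$. The average over $\xi_q$ telescopes:
$$
g(x+B_q)-g(x)=h_q^{-1}\,\mathbb E\big[f(x+\zeta+h_qB_q)-f(x+\zeta)\big].
$$
By Jensen's inequality and (6), the squares of these increments sum over $x$ to at most $4D_q(f)/h_q^2$. Since $s_q/h_q\le2p^7$, Lemma 5.1 gives
$$
S_{\mathcal X^\circ}(g)\le192\,p^{17}D(f).
$$

There are at most $p^4/4$ subarrays. Adding the terms $\xi_qB_q$ one at a time, and using Cauchy–Schwarz and (6), we get $\sum_{\mathcal X^\circ}(g-f)^2\le p^4D(f)$. So if $a$ is the mean of $g$ on $\mathcal X^\circ$, then
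$$
\sum_{x\in\mathcal X^\circ}(f(x)-a)^2\le385\,p^{17}D(f). \tag{7}
$$

*Moving into $\mathcal X^\circ$.* We define a random map $\Phi$ on $\mathcal X$ by visiting the cells in a fixed order. At cell $(i,j)$, do nothing if the current table has $x_{ij}\ge\theta_{ij}$.

Otherwise $\theta_{ij}\ge1$. Let $x_{il}$ and $x_{kj}$ be the first largest entries of row $i$ and column $j$. Both are at least $s_{ij}/p\ge2p^4\theta_{ij}$, so $l\ne j$ and $k\ne i$. Draw $t$ uniformly from $\{1,\dots,p^4\}$, and add
$$
t\,\theta_{ij}\,(1_{ij}+1_{kl}-1_{il}-1_{kj}).
$$
Cell $(i,j)$ now meets its threshold. The two decreased entries keep at least half their values, so they remain at least $r_i/(2p)\ge\theta_{il}$ and $c_j/(2p)\ge\theta_{kj}$ respectively. Thus $\Phi(x)\in\mathcal X^\circ$.

Suppose that a non-trivial step at $(i,j)$ produces $y$. Then $t=\lfloor y_{ij}/\theta_{ij}\rfloor$, so $y$ has at most one such predecessor for each $(k,l)$. The transition matrix of the step therefore has column sums at most $1+p^2/p^4$. If we start with unit mass on every table, the mass on any table never exceeds $(1+p^{-2})^{p^2}<3$.

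By (6), the expected squared increment of $f$ at the step for $(i,j)$, summed over initial tables, is at most $12\sum_{q\ni(i,j)}D_q(f)$. Each $q$ contains four cells, and there are at most $p^2$ steps. Hence
$$
\sum_{x\in\mathcal X}\mathbb E\big(f(\Phi(x))-f(x)\big)^2\le48\,p^2D(f).
$$
Combining this with the mass bound and (7),
$$
S_{\mathcal X}(f)\le\sum_{x\in\mathcal X}(f(x)-a)^2\le96\,p^2D(f)+6\sum_{y\in\mathcal X^\circ}(f(y)-a)^2\le2400\,p^{17}D(f).\qquad∎
$$

### Proof of Theorem 5.3

For DS,
$$
\mathcal E_Q(f)=\frac{D(f)}{\binom I2\binom J2}\ge\frac{4D(f)}{p^4}.
$$

For WGS, summing over the lines $L$ in the direction of each $z$ gives
$$
\mathcal E_Q(f)=\sum_z\sum_L\ \min_a\sum_{x\in L}\mathbb V_x(z)\,(f(x)-a)^2 .
$$
For the subarray $q$ on rows $i,k$ and columns $j,l$, let $z_q$ consist of the walk $j,i,l,k,j$ and its reverse. Its lines are the $q$-lines.

On a $q$-line with at least two points, every table is positive on both cells of one diagonal of $q$. One of the two walks in $z_q$ can then be selected. It requires four uniform choices, each from at most $p$ options, after which the walk closes automatically. So $\mathbb V_x(z_q)\ge p^{-4}$ on such lines, and $\mathcal E_Q(f)\ge D(f)/p^4$.

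Both bounds now follow from Lemma 5.2. ∎

### Proof of Proposition 5.4

The tables are the perfect matchings of $R_k$. Let $f=\pm1$ record the chain into which $b_0$ is matched. By symmetry, $S_{\mathcal G}(f)=|\mathcal G|$.

The walk moves from columns to rows along matched cells, and from rows to columns along empty cells. Empty cells cannot decrease, so any non-trivial update decreases each matched cell by at least its number of visits. Such an update is possible only if the walk is a simple cycle.

To change $f$, this cycle must contain $b_0$, and so must run through both chains. In the chain whose blocks are matched internally, it must step from $a_i$ to $b_{i-1}$ for every $1\le i\le k$.

At $a_i$ the walk has two available columns, and it chooses between them by a fair coin unless $W_0$ is adjacent to $a_i$. Any column is adjacent to at most two of these $k$ rows. Hence $f$ changes with probability at most $2^{2-k}$ from every state, and $\mathcal E_Q(f)\le2^{3-k}|\mathcal G|$. ∎
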